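# Non-Gibbsianness of a spin system with positive rates and a hard-core degeneration

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study invariant measures of spin systems on $\mathbb Z^d$ without detailed balance. Liggett conjectured in 1985 that every such system with translation invariant, finite range and strictly positive rates has an invariant Gibbs measure. We show that the conjecture fails in every dimension $d\ge2$. The counterexample is nearest-neighbor, attractive and exponentially ergodic, and the counterexamples contain an open set of nearest-neighbor rates. For the proof we condition on a large region being fully occupied. The past of the process then degenerates to a hard-core lattice gas at high fugacity, whose long-range order is incompatible with the Gibbs property.

## 1 Introduction

Spin systems are among the basic models of statistical mechanics out of equilibrium. A spin system is a Markov process on $\{0,1\}^{\mathbb Z^d}$ in which the coordinate at $x$ flips at rate $c(x,\eta)$ when the configuration is $\eta$ (see [Lig, Chapter III]). When the rates satisfy detailed balance with respect to a potential, as in the stochastic Ising model, the Gibbs measures of that potential are invariant.

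Without detailed balance there is usually no formula for an invariant measure, and one asks whether it is nevertheless a Gibbs measure for some potential. Here a *potential* is a family $(\Phi_A)$ indexed by the finite sets $A\subset\mathbb Z^d$, where $\Phi_A$ depends only on the spins in $A$ and $\sum_{A\ni x}\|\Phi_A\|_\infty<\infty$ for each $x$. The conditional law of one spin given all the others is then a continuous function of those spins. This property, called *quasilocality*, is a weak form of the spatial Markov property.

The following conjecture goes back to Liggett's book.

**Conjecture 1.1** ([Lig, p. 224]; see also [EFS, Section 4.5.4]). *Every spin system on $\mathbb Z^d$ with translation invariant, finite range and strictly positive rates has an invariant measure that is a Gibbs measure.*

The conjecture holds under detailed balance. It also holds at high noise, where the interaction is small compared with the smallest rate (see [MV], and [LMS] for discrete time). The existence of an invariant Gibbs measure is moreover the starting assumption of the relative entropy method for irreversible dynamics [Kün, JK].

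On the other hand, Lebowitz and Schonmann [LS] argued that nonequilibrium stationary states should generally not be quasilocal. Van Enter, Fernández and Sokal [EFS] suspected that Conjecture 1.1 is false, and proposed Toom's model as a candidate. Non-Gibbsian invariant measures have been found for the voter model [LS], for a cluster dynamics [MS], and for Toom-type automata with one-sided noise [FT]. Each of these either has vanishing rates or is not of finite range. Each proof shows that a constant configuration on a large box has probability decaying more slowly than exponentially in the volume. To our knowledge, no counterexample to Conjecture 1.1 has been given.

We give one. Let $\pi_x(\eta)=\prod_{y\sim x}\eta_y$ be the indicator that all $2d$ neighbors of $x$ are occupied. Each site is updated at rate $1$. It becomes occupied with probability $\delta+\epsilon\pi_x(\eta)$, and vacant otherwise. We also allow a small arbitrary perturbation, so the rates are

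$$
c(x,\eta)=\begin{cases}\delta+\epsilon\pi_x(\eta)+\kappa h(x,\eta), & \eta_x=0,\\ 1-\delta-\kappa-\epsilon\pi_x(\eta)+\kappa h(x,\eta), & \eta_x=1.\end{cases}\tag{1.1}
$$

Here $h$ is any translation invariant function with values in $[0,1]$ that depends only on the spins at $x$ and its neighbors.

**Theorem 1.2.** *For each $d\ge2$ there are constants $\lambda_0,a>1$ with the following property. Suppose that $\delta,\epsilon>0$ and*

$$
\lambda:=\epsilon/\delta\ge\lambda_0,\qquad \epsilon\le\lambda^{-a},\qquad 0\le\kappa\le\epsilon^2 .\tag{1.2}
$$

*Then the rates (1.1) are strictly positive, and the spin system converges exponentially fast to a unique invariant measure $\mu$. No version of $\mu(\eta_0=1\mid \eta_x,\ x\neq0)$ is continuous at the fully occupied configuration. In particular, $\mu$ is not a Gibbs measure for any potential, and Conjecture 1.1 is false.*

For $\kappa=0$ the system is attractive and invariant under all symmetries of the lattice. For fixed $\delta,\epsilon$ and $\kappa=\epsilon^2$, the rates (1.1) fill an open cube as the values of $h$ range over $(0,1)$. Thus the failure is stable.

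**Corollary 1.3.** *Let $d\ge2$, and identify translation invariant, strictly positive nearest-neighbor rates with points of $(0,\infty)^{2^{2d+1}}$. The set of rates for which no invariant measure is Gibbs has nonempty interior.*

**Remark 1.4.** The constants in Theorem 1.2 are not optimized. The theorem does not address $d=1$ or Toom's model itself.

Our strategy is taken from the disproof by Chu and Zhang [CZ] of the conjecture of Ouaki and Pitman [OP] that $2K-B$ is a five-dimensional Bessel process. There, a generator computation determines the drift that the process would have if it were Markov. Conditioning on a rare event then freezes a hidden variable, the slope of the concave majorant, and produces a smaller drift.

We use the same two steps for the spatial Markov property. If $\mu$ were quasilocal, the generator would force a site surrounded by occupied sites to be occupied with probability at least $\delta+\epsilon$. The hidden variable is now the way in which each particle was born. Conditioning on a fully occupied diamond freezes it into a checkerboard, and the probability at the center drops below $\epsilon$.

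That a phase transition of hidden variables can destroy quasilocality is known from the work of Griffiths and Pearce [GP], Israel [Isr], and [EFS] on renormalization maps. It was applied to time-evolved Ising measures in [EFHR]. In those works the hidden variables come from a given equilibrium model. Here they are the past of the stationary process, which has unbounded depth.

Section 2 recalls the graphical construction. Section 3 proves Theorem 1.2 from a freezing estimate, Proposition 3.2. In Section 4 we identify the hard-core degeneration of the past and prove the estimate, using Dobrushin's shift argument [Dob].

### Setup and notation

**Lattice.** Distances are in the $\ell^1$ norm, $D_r=\{x:|x|_1\le r\}$, and $e_1$ is the first unit vector. A site is even or odd according to the parity of $|x|_1$. We write $N(x)$ for the set of neighbors of $x$. For a set $A$ we put $N(A)=\bigcup_{x\in A}N(x)$ and $A^\circ=\{x\in A:N(x)\subset A\}$. We let $A^{(k)}$ be the set of sites within distance $k$ of $A$. The inner and outer boundaries are $\partial^-A=A\setminus A^\circ$ and $\partial^+A=A^{(1)}\setminus A$, and $\partial A$ is their union.

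**Occupation probabilities.** For finite $A$, let $E_A$ be the event that the stationary process equals $1$ on $A$ at time $0$. Put $\rho(A)=\mathbb P[E_A]$.

**Constants.** We assume (1.2), with $\lambda_0$ and $a$ large enough depending on $d$. In particular $\epsilon$ is small. The letter $C$ denotes constants that depend only on $d$ and may change from line to line.

## 2 Preliminaries on the graphical construction

We use the graphical construction of Harris [Har], explored backward in time as with the clans of ancestors of [FFG].

Attach to each site an independent rate one Poisson process on $\mathbb R$, whose points we call *marks*. Each mark independently receives one of four labels, which determines the update at its site $x$.

| label | probability | update | cost |
|---|---|---|---|
| $0$ | $1-\delta-\epsilon-\kappa$ | set $\eta_x=0$ | $0$ |
| $1$ | $\delta$ | set $\eta_x=1$ | $1$ |
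| $\wedge$ | $\epsilon$ | set $\eta_x=\pi_x(\eta)$ | $1$ |
| $*$ | $\kappa$ | flip $\eta_x$ with probability $h(x,\eta)$ | $2$ |

A $*$-mark carries an independent uniform variable that decides the flip. These updates give the rates (1.1), which lie in $[\delta,1]$. The *cost* is a bookkeeping device: a label of cost $j$ has probability at most $\epsilon^j$. We call all the data attached to a site its *column*. The columns are i.i.d.

A mark at time $-t<0$ has *depth* $t$. The *root* of $x$ is the last mark at $x$ before time $0$, and $\tau_x$ is its depth. The $\tau_x$ are independent standard exponential variables, independent of the labels.

A $\wedge$-mark at $x$ *queries* the sites of $N(x)$, and a $*$-mark queries those of $N(x)\cup\{x\}$. Other marks query nothing. The *children* of a mark are the last marks strictly before it at the sites it queries. The *clan* of a finite set $A$ consists of the roots of the sites of $A$ and all their descendants.

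The *value* of a mark is the spin just after the update. It is determined by the mark and the values of its children.

**Lemma 2.1.** *Almost surely all clans are finite. The values of the roots form a configuration whose law $\mu$ is translation invariant and is the unique invariant measure. From any initial configuration, the law on $A$ at time $t$ is within $|A|e^{-t/2}$ of $\mu$ in total variation.*

*Proof.* Run time backward from the set $A$. Whenever a site of the current set meets a mark, remove the site and add the sites that the mark queries. The size of this set is dominated by a rate one branching process with mean offspring $2d\epsilon+(2d+1)\kappa\le1/2$. Hence the set is nonempty at depth $t$ with probability at most $|A|e^{-t/2}$, and the clan is finite. If the set is empty at depth $t$, the spins on $A$ at time $0$ do not depend on the configuration at time $-t$. All the assertions follow. ∎

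Note that $E_A$ is the event that all roots in $A$ have value $1$, so $\rho(A)\ge\delta^{|A|}>0$.

For a finite set $R\subset K\subset\mathbb Z^d$, the *clan of $R$ within $K$* is the set of marks reached from the roots of $R$ by steps from parent to child that stay in $K$. It depends only on the columns in $K$.

**Lemma 2.2.** *For each integer $j\ge0$, the clan of $R$ within $K$ has total cost at least $j$ with probability at most $C^{|R|+j}\epsilon^j$.*

*Proof.* We may assume $j\ge1$. Condition on the times of all marks, and reveal the labels of this clan in order of increasing depth. Whether a mark belongs to the clan is decided by the labels already revealed. So a given word of total cost $i$ is the revealed word with probability at most $\epsilon^i$.

A mark with children has cost at least $1$ and has at most $2d+1$ children. Thus a revealed word of cost $i$ has length at most $|R|+(2d+1)i$. The probability in question is therefore at most

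$$
\sum_{i\ge j}4^{|R|+(2d+1)i+1}\epsilon^i\le C^{|R|+j}\epsilon^j. \qquad ∎
$$

Now fix a finite set $A$ and work on $E_A$. By a *clan mark* we mean a mark in the clan of $A$. Every root in $A$ has value $1$, and so has positive cost. We single out three kinds of sites.

- A site $x\in\mathbb Z^d$ is *heavy* if the clan marks at $x$ have total cost at least $1+\mathbf 1_{x\in A}$. Let $\mathcal H$ be the finite set of heavy sites.
- A site $x\in A$ is a *source* if its root is a $1$-mark and is the only clan mark at $x$.
- A site $x\in A$ is a *gate* if it is not heavy and its root is a $\wedge$-mark.

**Lemma 2.3.** *On $E_A$ the following hold.*

1. *A clan mark with children either lies at a heavy site or is the root of a gate.*
2. *No two gates are adjacent.*
3. *Each $x\in A$ at distance at least $3$ from $\mathcal H$ is either a source, or a gate all of whose neighbors are sources.*

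*Proof.* At a site that is not heavy, a clan mark of positive cost must be the root of a site in $A$, and it must have cost $1$. This gives part 1.

The root of a gate is a $\wedge$-mark of value $1$. So its children have value $1$, and hence positive cost. Suppose that $x\sim y$ are gates with $\tau_x>\tau_y$. The child at $y$ of the root of $x$ is then a second clan mark of positive cost at $y$. Thus $y$ is heavy, a contradiction. This gives part 2.

For part 3, let $y$ be at distance at least $2$ from $\mathcal H$. Suppose that $y$ carries a clan mark that is not the root of a site in $A$. By part 1, this mark is a child of the root of a gate. It therefore has positive cost, which makes $y$ heavy, a contradiction. So either $y\notin A$ and $y$ carries no clan mark, or $y$ is a source or a gate.

This applies to $x$ and to its neighbors. If $x$ is a gate, each neighbor carries a clan mark, and by part 2 it is a source. ∎

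## 3 A proof of Theorem 1.2 by contradiction

We prepare two estimates on the ratios $\rho(A)/\rho(A\setminus\{x\})$. The first is what the generator says about them.

**Lemma 3.1.** *For every finite set $A$,*

$$
(\delta+\epsilon)\sum_{x\in A^\circ}\rho(A\setminus\{x\})\le|A|\,\rho(A).
$$

*Proof.* Apply the generator to $\prod_{x\in A}\eta_x$ and integrate against $\mu$. This gives

$$
0=\sum_{x\in A}\int c(x,\eta)(1-2\eta_x)\prod_{y\in A\setminus\{x\}}\eta_y\,d\mu .
$$

Each term is at least $-\rho(A)$, since $c\le1$. If $x\in A^\circ$, then $\pi_x=1$ wherever the product is nonzero. In that case $c\ge\delta+\epsilon$ when $\eta_x=0$, and $c\le1-\delta-\epsilon$ when $\eta_x=1$. The term at $x$ is then at least $(\delta+\epsilon)\rho(A\setminus\{x\})-\rho(A)$. Summing over $x$ proves the lemma. ∎

The second estimate comes from conditioning on a rare event. On $E_A$, call an even site of $A$ *good* if it is a gate and all its neighbors are sources. The next proposition is proved in Section 4.

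**Proposition 3.2.** *Let $r\ge3$ be odd and $A=D_r$. For every even $z\in A$,*

$$
\mathbb P[z\text{ is not good}\mid E_A]\le C/\lambda .
$$

A good site must be updated after all its neighbors. We now show that this constraint costs a fixed factor.

**Lemma 3.3.** *Let $r\ge3$ be odd and $A=D_r$. Let $G\subset E_A$ be the event that all sites of $N(e_1)$ are good. Then*

$$
\mathbb P[G]\le\frac{2d}{2d+1}\,\epsilon\,\rho(A\setminus\{0\}).
$$

*Proof.* Put $y=e_1$, $U=N(y)\cup\{y\}$ and $M=\partial^+U$. Thus $0\in N(y)$, and $M=N(N(y))\setminus\{y\}$ is contained in $A$. Let $H$ be the event that:

- the clan of $A\setminus U$ has no mark in $U$;
- all roots in $A\setminus U$ have value $1$;
- all roots in $M$ are $1$-marks.

This event depends only on the columns outside $U$. For $z\in N(y)$, let $B_z$ be the event that the root of $z$ is a $\wedge$-mark and $\tau_z<\tau_w$ for all $w\sim z$. Let $B$ be the event that the root of $y$ is a $1$-mark. We claim that

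$$
G\subset H\cap B\cap\bigcap_{z\in N(y)}B_z,\qquad H\cap B\cap\bigcap_{z\in N(y)\setminus\{0\}}B_z\subset E_{A\setminus\{0\}}.\tag{3.1}
$$

On $G$, all sites of $M\cup\{y\}$ are sources. So no clan mark outside $U$ queries $U$, and the children of each root in $N(y)$ are themselves roots. This gives the first inclusion. For the second, note that on $H\cap B\cap B_z$ the children of the root of $z$ are $1$-marks.

Condition on the columns outside $U$, and suppose that $H$ holds. For $z\in N(y)$ let $b_z=\min\{1-e^{-\tau_w}:w\in N(z)\setminus\{y\}\}$, and put

$$
\psi(u)=\prod_{z\in N(y)\setminus\{0\}}\min(u,b_z).
$$

The variable $1-e^{-\tau_y}$ is uniform on $[0,1]$. Given that it equals $u$, the events $B_z$ are independent, with probabilities $\epsilon\min(u,b_z)$. By (3.1), the conditional probability of $G$ is at most $\delta\epsilon^{2d}\int_0^1u\psi(u)\,du$. The conditional probability of $E_{A\setminus\{0\}}$ is at least $\delta\epsilon^{2d-1}\int_0^1\psi(u)\,du$.

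Let $u_*=2d/(2d+1)$. The function $\psi(u)/u^{2d-1}$ is nonincreasing, and $\int_0^1(u-u_*)u^{2d-1}\,du=0$. Hence $\int_0^1(u-u_*)\psi(u)\,du\le0$. The lemma follows on taking expectations. ∎

*Proof of Theorem 1.2.* Positivity of the rates and ergodicity were shown in Section 2. Suppose that $\mu(\eta_0=1\mid\eta_x,\ x\ne0)$ has a version $\gamma$ that is continuous at the fully occupied configuration. Let $\gamma_*$ be its value there.

The two estimates above see different things. Lemma 3.1 averages over both sublattices, and so determines what a single limiting value $\gamma_*$ would have to be. Lemma 3.3 looks at one sublattice, after the shape of the conditioned region has selected a checkerboard. We show that the two are inconsistent.

For a finite set $\Lambda\ni0$, put

$$
p(\Lambda)=\frac{\rho(\Lambda)}{\rho(\Lambda\setminus\{0\})}.
$$

This is an average of $\gamma$ over configurations equal to $1$ on $\Lambda\setminus\{0\}$. So for each $\theta>0$ there is $m\ge1$ such that

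$$
|p(\Lambda)-\gamma_*|\le\theta\quad\text{for all finite }\Lambda\supset D_m.\tag{3.2}
$$

For $x\in D_{r-m}$, translation invariance and (3.2) give

$$
\frac{\rho(D_r)}{\rho(D_r\setminus\{x\})}=p(D_r-x)\le\gamma_*+\theta.
$$

Lemma 3.1 then yields $(\delta+\epsilon)|D_{r-m}|\le(\gamma_*+\theta)|D_r|$. Letting $r\to\infty$ and then $\theta\to0$, we obtain $\gamma_*\ge\delta+\epsilon$.

Now take $r\ge3$ odd. By Proposition 3.2 and a union bound, $\mathbb P[G\mid E_{D_r}]\ge\frac{4d+1}{4d+2}$ if $\lambda_0$ is large. Lemma 3.3 gives

$$
p(D_r)\le\frac{4d+2}{4d+1}\cdot\frac{2d}{2d+1}\,\epsilon=\frac{4d}{4d+1}\,\epsilon.
$$

Letting $r\to\infty$, we obtain $\gamma_*<\epsilon$, a contradiction. Since every Gibbs measure is quasilocal, $\mu$ is not Gibbs. ∎

## 4 A hard-core degeneration of the past

### 4.1 The limiting model

We first describe the past, given $E_A$, when $\epsilon\to0$ with $\lambda$ and $A$ fixed. This limit is not used in the proof of Proposition 3.2, but it explains why that proposition holds.

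**Proposition 4.1.** *Fix $\lambda\ge1$ and a finite set $A$. Let $\epsilon\to0$, with $\delta=\epsilon/\lambda$ and $\kappa\le\epsilon^2$. Then*

$$
\delta^{-|A|}\rho(A)\longrightarrow\sum_I\lambda^{|I|}\,\mathbb P[\tau_x<\tau_y\text{ for all }x\in I,\ y\sim x],
$$

*where $I$ ranges over the subsets of $A^\circ$ with no two adjacent sites. Given $E_A$, the limiting law of the set of gates is proportional to the summands.*

*Proof.* If $E_A$ holds and some site is heavy, the clan has cost at least $|A|+1$. By Lemma 2.2 this has probability $O(\epsilon^{|A|+1})$. If no site is heavy, Lemma 2.3 shows that the gates form a set $I$ as in the statement, and that all other sites of $A$ are sources.

This happens with a given $I$ exactly when the roots in $I$ are $\wedge$-marks, the roots in $A\setminus I$ are $1$-marks, and $\tau_x<\tau_y$ for all $x\in I$ and $y\sim x$. The probability of this is $\delta^{|A|}$ times the summand. ∎

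So the gates form a hard-core gas of fugacity $\lambda$, weighted by an ordering probability. For large $\lambda$ they should fill one sublattice. When $A=D_r$ with $r$ odd, the boundary sites are odd and are expensive to use as gates, which selects the even sublattice.

We need this conclusion at fixed $\epsilon$ and uniformly in $r$, so heavy sites cannot be ignored. We will erase the clusters of heavy sites that touch a contour, and leave all others in place.

### 4.2 Contours

From now on $A=D_r$ with $r\ge3$ odd. Then every even site of $A$ lies in $A^\circ$, every odd site outside $A$ has all its neighbors outside $A$, and $A^c$ is connected. Fix an even site $z\in A$. Suppose that $E_A$ holds and that $z$ is not good. We construct three sets $W$, $T$ and $K$.

Let $\mathcal G$ consist of the good sites and the even sites outside $A$. The set $\mathcal G\cup N(\mathcal G)$ contains $A^c$ but not $z$. Let $O$ be its connected component containing $A^c$. Define $W$ to be the connected component of $O^c$ containing $z$.

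Split $\mathcal H$ into *clusters*, by joining two heavy sites whenever their distance is at most $4$. Define $T$ to be the union of the clusters that come within distance $2$ of $\partial W$. Define $K$ to be the union of $T^{(2)}$ and all gates adjacent to $T^{(2)}$. Thus $T\subset K\subset T^{(3)}$, and these two sets may be empty.

**Lemma 4.2.** *The sets just constructed have the following properties.*

1. *Both $W$ and $W^c$ are connected, and $W\cup\partial^+W\subset A$. All sites of $\partial^-W$ are even, and all sites of $\partial^+W$ are odd.*
2. *Every site of $\partial W\setminus K$ is a source.*
3. *No clan mark at a site outside $K$ queries a site of $K$.*

*Proof.* The set $W^c$ is connected because $O$ is connected and every component of $O^c$ is adjacent to $O$. Also $W\subset A$, since $A^c\subset O$.

Let $u\in W$ and $v\notin W$ be adjacent. Then $v\in O$, and hence $u\notin\mathcal G\cup N(\mathcal G)$. It follows that $v\notin\mathcal G$, so $v\in N(\mathcal G)$. Thus $v$ is odd, while $u$ is even and not good. As $u$ is an even site of $A$, we have $v\in A$. This proves part 1.

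A site $x\in\partial W\setminus K$ is at distance at least $3$ from $\mathcal H$. By Lemma 2.3, if it is not a source, then it is a gate all of whose neighbors are sources. For $x\in\partial^-W$ this is impossible, since $x$ is not good. For $x\in\partial^+W$ it is also impossible, since $x$ has a neighbor in $\mathcal G$, and that neighbor is a gate or lies outside $A$. This proves part 2.

For part 3, Lemma 2.3 shows that it suffices to consider heavy sites and gates. A heavy site adjacent to $K$ is within distance $4$ of $T$, so it belongs to $T$. A gate adjacent to $T^{(2)}$ belongs to $K$ by definition. A gate cannot be adjacent to $K\setminus T^{(2)}$, because that set consists of gates. ∎

### 4.3 The Peierls estimate

Let $n(W)$ be the number of edges between $W$ and $W^c$.

**Lemma 4.3.** *Fix a possible outcome $(W,T,K)$ of the construction, and let $\mathcal A\subset E_A$ be the event that it occurs. With $n=n(W)$ and $t=|T|$,*

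$$
\mathbb P[\mathcal A\mid E_A]\le C^{n+t}\,\lambda^{-n/(2d)}\,(\lambda^{C}\epsilon)^{t}.
$$

*Proof.* Partition $\mathbb Z^d$ into $K$ and the four sets

$$
F^\pm=\partial^\pm W\setminus K,\qquad V^-=W^\circ\setminus K,\qquad V^+=\mathbb Z^d\setminus(W\cup\partial^+W\cup K).
$$

Then $F^+$, $F^-$ and $V^-$ lie in $A$. Any neighbor of $V^\pm$ lies in $V^\pm\cup F^\pm\cup K$, with the same sign throughout.

For each sign, consider the clan of $A\cap V^\pm$ within $V^\pm$. Compute the values of its marks by answering $1$ to every query of a site outside $V^\pm$. Let $\mathcal E^\pm$ be the event that all roots in $A\cap V^\pm$ get the value $1$, and that all queried sites outside $V^\pm$ lie in $F^\pm$.

For $v\in F^\pm$, let $q^\pm_v$ be the largest depth of a mark of this clan that queries $v$. Put $q_v^\pm=0$ if there is no such mark or if $v\notin F^\pm$. These objects depend only on the columns in $V^\pm$. Define

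$$
Y^\pm=\mathbb E\Big[\mathbf 1_{\mathcal E^\pm}\exp\Big(-\sum_vq_v^\pm\Big)\Big].
$$

We bound $\mathbb P[\mathcal A]$ from above and $\rho(A)$ from below, both in terms of $Y^+Y^-$.

*Step 1: the upper bound.* Suppose that $\mathcal A$ holds. By Lemma 4.2, a query from a clan mark in $V^\pm$ to a site outside $V^\pm$ goes to a source in $F^\pm$. It is therefore answered by the root of that source, which has value $1$. So $\mathcal E^+$ and $\mathcal E^-$ hold, and each $v\in F^\pm$ has a root that is a $1$-mark with $\tau_v>q_v^\pm$. Given the columns in $V^+\cup V^-$, the last requirement has probability $\delta\exp(-q_v^\pm)$, independently for different $v$.

By part 3 of Lemma 4.2, the clan marks in $K$ are exactly the clan of $A\cap K$ within $K$. The sites of $T$ are heavy, so this clan has cost at least $|A\cap K|+t$. This is an event for the columns in $K$. By independence and Lemma 2.2,

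$$
\mathbb P[\mathcal A]\le Y^+Y^-\,\delta^{|F^+|+|F^-|}\,C^{|K|}\,\epsilon^{|A\cap K|+t}.\tag{4.1}
$$

*Step 2: the geometry of the shift.* Let

$$
L=\{u\in W:u-e_1\notin W\}\subset\partial^-W.
$$

Let $W_{\rm e}$ and $W_{\rm o}$ be the sets of even and odd sites of $W$. Every odd site of $W$ has all its neighbors in $W$. Counting the edges at even sites of $W$ gives $n=2d(|W_{\rm e}|-|W_{\rm o}|)$. Counting only those in the direction $-e_1$ gives $|L|=|W_{\rm e}|-|W_{\rm o}|$. Hence $|L|=n/(2d)$.

The sets $V^-+e_1$ and $L$ are disjoint subsets of $W$, so they are also disjoint from $V^+$. Put

$$
S=A\setminus\big(V^+\cup(V^-+e_1)\cup L\big).
$$

We claim that

$$
F^+\cup(F^-+e_1)\cup N(L)\subset S.\tag{4.2}
$$

All three sets consist of odd sites of $W\cup\partial^+W$. So they lie in $A$ and avoid both $V^+$ and $L$. It remains to see that they avoid $V^-+e_1$. For $F^+$ this holds because $V^-+e_1\subset W$. For $F^-+e_1$ it holds because $F^-\cap V^-=\emptyset$. Finally, suppose that $v\sim u\in L$ and $v-e_1\in V^-$. Since $V^-\subset W^\circ$, we get $u-e_1\in W$, contrary to the definition of $L$. This proves (4.2).

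The shift preserves the size of $V^-$, so

$$
m:=|S|+|L|=|F^+|+|F^-|+|A\cap K|\le2n+|K|.\tag{4.3}
$$

*Step 3: the lower bound.* Impose the following conditions, which concern four disjoint sets of columns.

- On $V^+$, the event $\mathcal E^+$ holds.
- On $V^-+e_1$, the translate of $\mathcal E^-$ by $e_1$ holds. Write $\tilde q_v$ for the corresponding query depths, which vanish outside $F^-+e_1$.
- The root of each $v\in S$ is a $1$-mark, and $\tau_v>1+q_v^++\tilde q_v$.
- The root of each $u\in L$ is a $\wedge$-mark, and $\tau_u<1$.

By (4.2), every query that was assumed to have answer $1$ is now answered by a $1$-mark. Also by (4.2), the children of the roots in $L$ are $1$-marks. So these conditions imply $E_A$. Using translation invariance, (4.2), and $1-e^{-1}\ge e^{-1}$, we get

$$
\rho(A)\ge Y^+Y^-(\delta/e)^{|S|}(\epsilon/e)^{|L|}=Y^+Y^-e^{-m}\delta^m\lambda^{n/(2d)}.\tag{4.4}
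$$

Combining (4.1), (4.3) and (4.4) gives

$$
\mathbb P[\mathcal A\mid E_A]\le e^{2n+|K|}\,C^{|K|}\,\lambda^{-n/(2d)}\,\lambda^{|A\cap K|}\,\epsilon^t.
$$

Since $|K|\le Ct$, the lemma follows. ∎

*Proof of Proposition 3.2.* We sum Lemma 4.3 over $(W,T,K)$. We use the standard contour count for $d\ge2$: there are at most $C^n$ finite sets $W\ni z$ such that $W$ and $W^c$ are connected and $n(W)=n$ (see [Rue, Section 5.3] and [LM]). Each such set has $n\ge2d$.

Given $W$, a set $T$ of size $t$ can be recovered by a search. Test sites one at a time in a fixed order, each time taking an untested site within distance $4$ of $\partial W$ or of a site of $T$ already found. The search finds all of $T$ after at most $C(n+t)$ tests. So there are at most $C^{n+t}$ choices of $T$. Given $T$, there are at most $C^t$ choices of $K\subset T^{(3)}$. Therefore

$$
\mathbb P[z\text{ is not good}\mid E_A]\le\sum_{n\ge2d}\big(C\lambda^{-1/(2d)}\big)^n\sum_{t\ge0}\big(C\lambda^C\epsilon\big)^t.
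$$

If $a$ and $\lambda_0$ are large enough, (1.2) makes the ratios of both geometric series at most $1/2$. The right-hand side is then at most $C/\lambda$. ∎
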